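\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\VV}{\mathcal V}
\newcommand{\Ar}{\mathcal A}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathrm{II}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Black hole uniqueness without symmetry]{Black hole uniqueness without symmetry:\\ the Einstein filling of least action at high temperature}
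\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hawking and Page compared the actions of three explicit Einstein metrics with conformal infinity $\Sp^1\times\Sp^{n-1}$ and found that the large Schwarzschild--Anti de Sitter black hole has the least action when the circle is short. We prove that, for short circles and every $n\geq3$, this black hole is the unique minimizer among \emph{all} Einstein fillings. No assumption is made on symmetry, topology or curvature. It is also the unique filling of greatest energy. The proof replaces the pseudo-radial function of static black hole uniqueness by a map that exists on every filling.
\end{abstract}

\maketitle

\section{Introduction}

With a negative cosmological constant, the black hole uniqueness problem asks to what extent a vacuum solution is determined by its conformal infinity and its temperature. Most of what is known concerns static solutions. Chru\'sciel and Simon~\cite{CS} compared such a solution with the Kottler metric of the same surface gravity. For hyperbolic infinity and nonpositive mass, this led to the uniqueness theorem of Lee and Neves~\cite{LN}, which Borghini~\cite{Bor} reproved by means of a pseudo-radial function. Harvie and Wang~\cite{HW} treated toroidal infinity and obtained partial results for spherical infinity.

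In Riemannian signature the question makes sense with no Killing field at all. The temperature is then the inverse length $1/\beta$ of a circle at infinity, and the competitors are all the Einstein manifolds bounded by $\Sp^1_\beta\times\Sp^{n-1}$. Plain uniqueness fails, because for small $\beta$ there are at least three of them: a quotient of hyperbolic space, a small black hole and a large one. The relevant filling is the one of least action, that is, of least renormalized volume~\cite{BMW,GW}. Hawking and Page~\cite{HP} showed that at high temperature the large black hole wins among these three. Witten's description of thermal gauge theories~\cite{Wit} rests on the expectation that no unknown filling does better. We prove that this expectation is correct when $\beta$ is small.

To our knowledge, earlier results on arbitrary fillings concern the hyperbolic one. Chang, Yang and Zhang~\cite{CYZ} proved that it is the only filling when $\beta$ is large. For static fillings and $n=3$, the comparison of actions would follow from the Penrose inequality announced in~\cite{OAI}, which we do not use. One cannot take symmetry for granted: Delay~\cite{Del} has constructed black holes, with nonround Einstein cross sections, to which some Killing fields of the conformal infinity do not extend.

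Let us describe the setting. We fix $n\geq3$, denote by $\tau$ the coordinate on $\Sp^1_\beta=\R/\beta\mathbb Z$, and write $\omega$ and $\sigma$ for the position vector and the metric of the unit sphere $\Sp^{n-1}\subset\R^n$.

\begin{definition}
A \emph{filling} is a connected, smoothly conformally compact manifold $(X^{n+1},g)$ with $\Ric=-n\,g$ and conformal infinity $(\Sp^1_\beta\times\Sp^{n-1},[d\tau^2+\sigma])$.
\end{definition}

A filling is orientable, as one sees by applying the connectedness theorem of~\cite{WY} to its orientation cover. The hyperbolic filling, or \emph{thermal Anti de Sitter space}, has metric
$$
g_H=x^{-2}\big[dx^2+(1+x^2/4)^2d\tau^2+(1-x^2/4)^2\sigma\big].
$$
Let $x$ be the geodesic defining function of an arbitrary filling for the boundary metric $d\tau^2+\sigma$. The Fefferman--Graham expansion~\cite{FG,CDLS} is determined by the boundary metric below order $n$, and so is its trace at order $n$. Hence
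\begin{equation}\label{eq:FG}
g=g_H+x^{n-2}\,T+O(x^{n+1}),\qquad \tr T=0,
\end{equation}
where $T$ is a symmetric tensor on $\pa X$ and the error is measured with $g$. The \emph{mass aspect}, or energy density, is the function $\mm=-\frac{n}{2(n-1)}T_{\tau\tau}$.

Our model is the \emph{large Schwarzschild--Anti de Sitter black hole}
\begin{equation}\label{eq:model}
X_0=\R^2\times\Sp^{n-1},\qquad g_0=\frac{dr^2}{U}+U\,d\tau^2+r^2\sigma,\qquad U=r^2+1-\frac{2m}{r^{n-2}}.
\end{equation}
Here $r\geq r_h$, the horizon radius $r_h$ is the larger solution of $nr_h+(n-2)/r_h=4\pi/\beta$, and $2m=r_h^n+r_h^{n-2}$. We call $T_0$ its tensor in~\eqref{eq:FG}. Its mass aspect is the constant $m$. Let $X_\delta$ and $X_{0,\delta}$ be the complements of the collars $\{x<\delta\}$. By~\eqref{eq:FG} the limit
$$
\VV(X)=\lim_{\delta\to0}\big[\Vol(X_\delta)-\Vol(X_{0,\delta})\big]
$$
exists. It is the difference of the renormalized volumes, and $n\VV(X)/8\pi G$ is the difference of the Euclidean actions.

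\begin{theorem}[Uniqueness of the filling of least action]\label{thm:main}
For every $n\geq3$ there are constants $\beta_n,C_n>0$, with $C_n\beta_n^2\leq1/2$, such that the following holds for $\beta\leq\beta_n$. Every filling $(X,g)$ of $\Sp^1_\beta\times\Sp^{n-1}$ satisfies $\mm\leq m$ pointwise and
\begin{equation}\label{eq:main}
\VV(X)\,\geq\,\frac{1-C_n\beta^2}{n}\int_{\pa X}(m-\mm)\,\geq\,0.
\end{equation}
If $\VV(X)=0$, or if $\int_{\pa X}(m-\mm)=0$, then $(X,g)$ is isometric to the black hole~\eqref{eq:model}.
\end{theorem}

\begin{remark}
Some upper bound on $\beta$ is necessary, since thermal Anti de Sitter space has smaller action when $\beta>2\pi/(n-1)$. We do not reach this threshold. See Section~\ref{sec:further}.
\end{remark}

Section~\ref{sec:static} recalls the static argument and collects preliminaries. In Section~\ref{sec:pr} we construct the pseudo-radial map and prove that $\mm\leq m$. Sections~\ref{sec:int} and~\ref{sec:ang} show that the energy deficit controls the distance from the model. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:further} discusses its sharpness and limitations.

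\section{The static argument and some preliminaries}\label{sec:static}

Three facts from the static theory guide us. The pseudo-radial function of~\cite{BM,Bor} is obtained by solving for $r$ the relation that the lapse satisfies on the model. First, for nonpositive masses its gradient is at most that of the model, and this bounds the mass aspect~\cite{CS}. Second, integrating the divergence of a radial vector field compares the solution with the model~\cite{Bor}. Third, the Komar identity expresses the volume through the data at infinity and the area of the zero set of a Killing field.

A general filling has no lapse. We will define both $r$ and $\tau$ by an elliptic system, chosen so that a sharp gradient estimate holds for positive mass. We will then imitate the Komar identity for a \emph{rotation} of $\Sp^{n-1}$, using a minimal graph in place of the missing Killing field. This gives~\eqref{eq:main} up to the area of the axis of the rotation. Most of the work goes into showing that, on average over the rotations, this area exceeds its model value by at most $C\beta^2$ times the \emph{energy deficit}
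$$
D=\int_{\pa X}(m-\mm)=\frac{n}{2(n-1)}\int_{\pa X}(T-T_0)_{\tau\tau}.
$$

From now on $r_h\geq2$. The symbol $O(x^s)$ denotes a bound near infinity, in the norm of $g$, on a quantity and its covariant derivatives. Such bounds may depend on $X$, as may bounds in terms of auxiliary parameters $\delta$ and $\ep$. In the other symbols $O(\cdot)$, and in $c$ and $C$, the constants depend only on $n$.

The next statement is essentially due to Lee~\cite{Lee}.

\begin{proposition}\label{pro:lee}
There is a positive function $u=1/x+O(x)$ with $\De u=(n+1)u$ and $u^2-|\na u|^2\geq(n-2)/n$. Moreover:
\begin{enumerate}
\item[(i)] $n^2\int f^2\leq4\int|\na f|^2$ for compactly supported $f$;
\item[(ii)] $s^{-n}\Vol\{u<s\}$ is nondecreasing in $s$;
\item[(iii)] there is a map $Y_1:X\to\R^n$ with $Y_1=\omega+O(x^2)$, $|Y_1|\leq C$ and $|\na Y_1|+|\De Y_1|\leq C/u$.
\end{enumerate}
\end{proposition}

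\begin{proof}
The indicial roots of $\De-(n+1)$ are $-1$ and $n+1$. As in~\cite{Lee}, there are solutions of $\De f=(n+1)f$ of the form
$$
u=\frac1x+\frac{n-2}{4n}\,x+O(x^{2}),\qquad u_i=\Big(\frac1x-\frac x4\Big)\omega^i+O(x^{2}).
$$
For any solution, the Bochner formula gives $\De(f^2-|\na f|^2)=-2|\na^2f-fg|^2$. So $f^2-|\na f|^2$ is bounded below by its infimum at infinity. For $f=u$ this is the claimed inequality.

It follows that $\De\log u\geq n$ and $|\na\log u|\leq1$. Integrating $f^2\De\log u$ gives (i). Integrating $\De\log u$ over $\{u<s\}$ gives $n\Vol\{u<s\}\leq s\frac{d}{ds}\Vol\{u<s\}$ for almost every $s$, hence (ii).

The Maximum Principle gives $|u_i|\leq u$. Set $Y_1^i=u_i/u$. The solution $f=u_i-Y_1^i(p)\,u$ vanishes at $p$ and satisfies $f^2-|\na f|^2\geq-C$. Thus $u|\na Y_1|\leq C$ at $p$. Finally, $\De Y_1=-2\la\na\log u,\na Y_1\ra$.
\end{proof}

\section{Pseudo-radial map}\label{sec:pr}

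Let $B$ be the plane with the smooth metric $b=dr^2/U+U d\tau^2$, and let $(e_r,e_\tau)$ be its polar orthonormal frame. We set
$$
\mu=\frac m{r^n},\qquad \eta=\frac{\sqrt U}{r},\qquad a=\frac{U'}{2r}=1+(n-2)\mu,\qquad P=\frac a\eta,\qquad w=\na^b\log r=\eta\,e_r.
$$
Then $\eta^2\leq5/4$ and $1\leq a\leq n$. The circles $\{r=\mathrm{const}\}$ have geodesic curvature $P$. If $K$ is the Gauss curvature of $b$, then
\begin{equation}\label{eq:base}
\na^b w=aI-w\otimes w,\qquad K=(n-1)a-n,\qquad a+K\geq0.
\end{equation}

For a map $\Psi:X\to B$, let $Q=d\Psi\,d\Psi^{\mathsf T}$. In an orthonormal frame of $B$ this reads $Q_{ij}=\la\na\Psi^i,\na\Psi^j\ra$. The map is $1$-Lipschitz exactly when $E=I-Q$ is nonnegative. We consider the system
\begin{equation}\label{eq:system}
\tr\na d\Psi=F\,w,\qquad F=n+1-\tr Q,
\end{equation}
which is solved by the projection $X_0\to B$. We write $r$ for $r\circ\Psi$, and likewise for functions of $r$, and we set $\vartheta=\tau\circ\Psi$. The two components of~\eqref{eq:system} are
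\begin{equation}\label{eq:components}
\De r=r\,(F\eta^2+a\tr Q),\qquad \dv(U\na\vartheta)=0.
\end{equation}
Finally, let $r_0(x)$ be the radial coordinate of the model, expressed in terms of $x$.

\begin{proposition}\label{pro:map}
There is a smooth solution $\Psi:X\to B$ of~\eqref{eq:system} such that $Q\leq I$ and $|r-u|\leq Cr_h$ on $X$, and
\begin{equation}\label{eq:asy}
r=r_0+O(x^{n-1/2}),\qquad\vartheta=\tau+O(x^{n+3/2}).
\end{equation}
In particular $E=x^n(T-T_0)_{\tau\tau}\,e_\tau\otimes e_\tau+O(x^{n+1/2})$, so that $\mm\leq m$.
\end{proposition}

We call $\Psi$ the \emph{pseudo-radial map}. The choice of $F$ is explained by the following lemma. It is a null vector argument in the manner of Hamilton~\cite{Ham}, and a two-dimensional counterpart of the gradient comparison in~\cite{BQ}.

\begin{lemma}\label{lem:interior}
Let $\Psi$ solve~\eqref{eq:system} on an $(n+1)$-manifold with $\Ric>-n\,g$. If $Q\leq I$ everywhere, then $Q<I$ in the interior.
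\end{lemma}

\begin{proof}
Otherwise $Q=\mathrm{diag}(1,q)$ at an interior point, in a frame $(e_1,e_2)$ that we extend by radial parallel transport. Write $\na\Psi^1=V_1$ and $\na\Psi^2=\sqrt q\,V_2$ with $V_1,V_2$ orthonormal, and set
$$
s=\na d\Psi^1(V_2,V_2),\qquad s'=\na d\Psi^2(V_1,V_2).
$$
From $\na Q_{11}=0$ we get $\na d\Psi^1(V_1,\cdot)=0$. Also $F=n-q$, $\na_{V_1}F=-2\sqrt q\,s'$ and $\na_{V_2}Q_{12}=\sqrt q\,s+s'$. The Bochner formula and~\eqref{eq:base} give
$$
\tfrac12\De Q_{11}>|\na d\Psi^1|^2-n-Kq+(n-q)(a-w_1^2)-2w_1\sqrt q\,s'.
$$
Let $y$ be a function vanishing at the point, with gradient $w_1\sqrt q\,V_2$ there. The function $E(e_1+ye_2,e_1+ye_2)$ has a minimum at the point, so
$$
0\geq\tfrac12\De Q_{11}+2w_1\sqrt q\,(\sqrt q\,s+s')-w_1^2\,q(1-q).
$$
The terms in $s'$ cancel. The trace of $\na d\Psi^1$ is $(n-q)w_1$, hence
$$
|\na d\Psi^1|^2+2w_1qs\,\geq\,(s+qw_1)^2+\frac{\big(nw_1-(s+qw_1)\big)^2}{n-1}-q^2w_1^2\,\geq\,(n-q^2)w_1^2.
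$$
Now the terms in $w_1^2$ cancel as well. We are left with $0>(n-q)a-n-Kq=(1-q)(a+K)$, which contradicts~\eqref{eq:base}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:map}]
\emph{Step 1: a family of Dirichlet problems.} For $k\in[0,1]$ we also use the base defined by $U=r^2+k-2m_kr^{2-n}$. Its horizon radius is the larger solution of $nr+(n-2)k/r=4\pi/\beta$, so $\tau$ still has period $\beta$. Formula~\eqref{eq:base} and Lemma~\ref{lem:interior} hold for all these bases, and $a-\eta^2=n\mu-k/r^2$.

Fix $k_1<1$, and then $\lambda<1$ such that $k_1(n-2\lambda^2)<(n-2)\lambda^2$. We solve~\eqref{eq:system} on $X_\delta$ with the metric $(1+\delta^3)g$, to which Lemma~\ref{lem:interior} applies, and with boundary values $r=R$, $\vartheta=\tau$. First we keep $k=0$ and increase $R$ from the horizon radius to $\lambda/\delta$. Then we keep $R=\lambda/\delta$ and increase $k$ to $k_1$.

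\emph{Step 2: boundary estimate.} We claim that, for small $\delta$, a solution in this family with $Q\leq I$ has $Q<I$ on $\pa X_\delta$. At the initial value of $R$ the solution is constant, because $r$ is subharmonic. So assume that $R$ is larger.

Let $\nu$ be the outer normal, and let $V$ be the unit vector along the tangential gradient $\na^\top\tau$. By~\eqref{eq:FG},
$$
H=n+\tfrac{n-2}{2}\delta^2+O(\delta^3),\qquad \II(V,V)=1+O(\delta^2).
$$
Set $s=R|\na^\top\tau|\leq R\delta$ and $q=\eta^2s^2$. Then $q$ stays away from $1$, and both $\na^\top q$ and $\sqrt U\De^\top\tau$ are $O(\delta^3)$. With $p=d\Psi(\nu)$ we have $Q=p\otimes p+q\,e_\tau\otimes e_\tau$. Thus $Q\leq I$ means $p_r^2+p_\tau^2/(1-q)\leq1$.

Suppose that equality holds at some point. There $v=(p_r,p_\tau/(1-q))$ is a null vector of $E$, so $\na_\nu Q(v,v)\geq0$. Moreover,
$$
v_r^2+(1-q)v_\tau^2=1,\qquad d\Psi^{\mathsf T}v=\nu+\sqrt q\,v_\tau V,\qquad F=n-q+q(1-q)v_\tau^2.
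$$
Equation~\eqref{eq:system} gives
$$
\la\na d\Psi(\nu,\nu),v\ra=(F\eta+qP)v_r-H+O(\delta^3).
$$
The tangential derivative of $p_r^2+p_\tau^2/(1-q)$ vanishes. Hence only the rotation of the polar frame contributes to $\la\na_Vp,v\ra$, up to $O(\delta^3)$, and
$$
\la\na d\Psi(\nu,V),v\ra=q^{3/2}Pv_rv_\tau-\sqrt q\,v_\tau\II(V,V)+O(\delta^3).
$$
Therefore
\begin{equation}\label{eq:hopf}
\tfrac12\na_\nu Q(v,v)=v_rB_1-H+qv_\tau^2\big(v_rB_2-\II(V,V)\big)+O(\delta^3),
\end{equation}
with the nonnegative coefficients
$$
B_1=\eta\big[n+s^2(n\mu-k/R^2)\big],\qquad B_2=\eta\big[1+s^2(n\mu-k/R^2)\big].
$$
For $k=0$ we have $B_1\leq n\sqrt{1-2\mu}\,(1+\mu)\leq n$. For $R=\lambda/\delta$ we have $B_1=n+k\delta^2(n-2\lambda^2)/(2\lambda^2)+O(\delta^3)$. In both cases $B_1\leq H-c'\delta^2$ for some $c'=c'(k_1,\lambda)>0$, and $B_2\leq1+O(\delta^2)$. Since $1-|v_r|\geq(1-q)v_\tau^2/2$, the right hand side of~\eqref{eq:hopf} is at most
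$$
-c'\delta^2-\big(1-q-O(\delta^2)\big)v_\tau^2+O(\delta^3)<0.
$$
This contradiction proves the claim.

\emph{Step 3: existence.} Identify each base with $\R^2$ by normal coordinates. Inverting the Dirichlet Laplacian turns~\eqref{eq:system} into a fixed point problem for a compact map of $\mathcal C^1(X_\delta,\R^2)$. Solutions with $Q\leq I$ are bounded in this space. By Lemma~\ref{lem:interior} and Step~2, none of them lies on the boundary of the open set $\{Q<I\}$. At the initial parameter the only such solution is constant, and its linearization $\De-(n+1)a$ is invertible. The Leray--Schauder degree is therefore $\pm1$, and there is a solution with $Q<I$ for $k=k_1$ and $R=\lambda/\delta$.

By~\eqref{eq:components} we have $r\leq R$ and $|\De_g r-(n+1)r|\leq Cr_h$. The Maximum Principle gives $|r-\lambda u|\leq Cr_h$. In a fixed collar, $|\na\vartheta|\leq2U^{-1/2}$ is then bounded by a fixed multiple of $x$. Integrating from $\pa X_\delta$, the same is true of $|\vartheta-\tau|$. Now let $\delta\to0$, and then $(k_1,\lambda)\to(1,1)$. Interior estimates give a smooth limit with $Q\leq I$, $|r-u|\leq Cr_h$ and $\vartheta-\tau=O(x)$.

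\emph{Step 4: asymptotics.} Suppose that $r-r_0=O(x^{s-1})$ with $1\leq s\leq n+\frac12$, as we know for $s=1$. By~\eqref{eq:FG} and~\eqref{eq:components},
$$
(\De+\na_{\na\log U})(\vartheta-\tau)=O(x^{s+1}).
$$
The indicial roots are $0$ and $n+2$. The barrier $x^{s+1}$ and interior estimates give $\vartheta-\tau=O(x^{s+1})$, and so $E=O(x^{\min(s,n)})$.

The first equation in~\eqref{eq:components} has the form $\De r=(n+1)r+h_1(r)+h_2(r)\tr Q$, where $h_1,h_2$ are linear combinations of $r^{-1}$ and $r^{1-n}$. Since $\tr(T-T_0)=0$, we have $\De_gr_0-\De_{g_0}r_0=O(x^n)$. Thus $(\De-n-1)(r-r_0)=O(x^{\min(s+1,n)})$, which gives $r-r_0=O(x^{\min(s+1,n-1/2)})$. Iterating, we obtain~\eqref{eq:asy}. The expansion of $E$ then follows from~\eqref{eq:FG}.
\end{proof}

\section{An integral estimate}\label{sec:int}

We now make the inequality $D\geq0$ quantitative. Set
$$
t=\tr E\in[0,2],\qquad\ell=\log r,\qquad A=g-\Psi^*b,\qquad S=\na d\Psi-A\otimes w.
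$$
On the model, $A$ is the metric of the spheres and $t$ and $S$ vanish. In general $\tr A=F=n-1+t$, the tensor $S$ is traceless, and $t,S=O(x^n)$. For a function $f$ on $B$,
\begin{equation}\label{eq:chain}
\na^2(f\circ\Psi)=\Psi^*\na_b^2f+df(w)\,A+df(S).
\end{equation}
We also have $A(\na\Psi^i)=E_{ij}\na\Psi^j$. These facts give
\begin{equation}\label{eq:ell}
\begin{gathered}
\na^2\ell=a\Psi^*b-d\ell^2+\eta^2A+\la w,S\ra,\qquad |\na t|\leq C(|S|+\eta t),\\
\eta^2(1-t)\leq|\na\ell|^2\leq\eta^2,\qquad
\De\ell=F\eta^2+a\tr Q-|\na\ell|^2=2a+(n-2)\eta^2+O(t).
\end{gathered}
\end{equation}
Where $r>r_h$ we further define
$$
L=\log\sqrt U,\quad\theta=\sqrt U\,\na\vartheta,\quad q=|\theta|^2,\quad e=E_{\tau\tau}=1-q,\quad\xi=\la\theta,\na L\ra=-PE_{r\tau},
$$
and $S^\tau=\la S,e_\tau\ra$.

\begin{lemma}
The following identities hold:
\begin{gather}
|S|^2=-\dv\big(\tfrac12\na t+2A\na\ell\big)+O\big(t\,(\eta^2+\tr Q)\big),\label{eq:trace}\\
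\dv\big(\tfrac12\na q+2\xi\theta\big)=|S^\tau|^2+q(\De L-n)-2\xi^2,\label{eq:tau}\\
\De L=n+(a+K+P^2)E_{rr}+(a-P^2)e.\label{eq:L}
\end{gather}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:system} implies $\dv A=\frac12dF-F\,d\ell$. Together with the Bochner formula, this gives
\begin{align*}
\tfrac12\De\tr Q&=|\na d\Psi|^2-n\tr Q-2K\det Q+\dv(F\na\ell)-F^2\eta^2,\\
|\na d\Psi|^2&=|S|^2+2\la\na^2\ell+d\ell^2-a\Psi^*b,A\ra-\eta^2|A|^2,\\
2\la\na^2\ell,A\ra&=\dv(2A\na\ell-F\na\ell)+F\De\ell+2F|\na\ell|^2.
\end{align*}
So the remainder in~\eqref{eq:trace} equals
$$
\big[(n-aF)\tr Q+2K\det Q+2a\tr(QE)\big]+\big[\eta^2|A|^2-F|\na\ell|^2-2A(\na\ell,\na\ell)\big].
$$
The first bracket vanishes at $Q=0$ and at $Q=I$, hence it is $O(t\tr Q)$. The second is $O(t\eta^2)$.

By~\eqref{eq:chain} we have $\na_i\theta_j=S^\tau_{ij}-\theta_i\na_jL$. Consequently
\begin{equation}\label{eq:dq}
\dv\theta=-\xi,\qquad\tfrac12\na q=S^\tau\theta-\xi\theta.
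\end{equation}
The Ricci identity gives $\dv S^\tau=-\na\xi+(\De L-n)\theta+S^\tau\na L-\xi\na L$. Hence
$$
\dv(S^\tau\theta)=|S^\tau|^2+q(\De L-n)-\la\theta,\na\xi\ra-\xi^2.
$$
Adding $\dv(\xi\theta)=\la\theta,\na\xi\ra-\xi^2$ yields~\eqref{eq:tau}. Finally, \eqref{eq:L} is the trace of~\eqref{eq:chain}, because $\na_b^2L=\mathrm{diag}(-K-P^2,P^2)$ and $dL(w)=a$.
\end{proof}

\begin{proposition}\label{pro:int}
We have $\displaystyle\int_X\Big(\frac{r_h}r\Big)^{1/2}\big(|S|^2+t\big)\leq CD$.
\end{proposition}

\begin{proof}
\emph{Step 1: the far region.} Let $R=\Lambda r_h$, where $\Lambda$ is large and depends only on $n$. For $r\geq R$,
\begin{equation}\label{eq:far}
|P^2-1|+|\eta^2-1|+|a-1|+|a+K|\leq C(r_h/r)^2.
\end{equation}
Set $y=(R/r)^{1/2}$ and $\gamma=(1-y)_+^2$. With primes denoting derivatives in $\ell$, we have $\gamma'=y(1-y)_+\geq y\gamma$ and $\gamma''\geq-\gamma'/2$. Hence $\De\gamma\geq\gamma'$ by~\eqref{eq:ell}.

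We multiply~\eqref{eq:tau} by $\gamma$ and integrate. By Proposition~\ref{pro:map} the flux at infinity is $(n-1)D$. Since $\xi\la\theta,\na\gamma\ra\geq0$, we obtain
\begin{equation}\label{eq:flux}
(n-1)D\geq\int\gamma\big[|S^\tau|^2+q(\De L-n)-2\xi^2\big]+\frac12\int\gamma'e.
\end{equation}

The bracket need not be positive, and we use a Hardy inequality to compensate. By~\eqref{eq:dq},
$$
\dv(\gamma e^2\na L)=\gamma e^2\De L+e^2\la\na\gamma,\na L\ra+4\gamma e\xi^2-4\gamma e\,S^\tau(\theta,\na L).
$$
The two middle terms are nonnegative. The symmetric part of $\theta\otimes\na L$ has squared norm $\frac12P^2[(1-e)(1-E_{rr})+E_{r\tau}^2]$. This is at most $P^2/2$, because $E_{r\tau}^2\leq eE_{rr}$. Integrating and using~\eqref{eq:L}, \eqref{eq:far} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:hardy}
\int\gamma|S^\tau|^2\geq\Big(\frac{n^2}8-\frac C{\Lambda^2}\Big)\int\gamma e^2\geq\frac{11}{10}\int\gamma e^2.
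\end{equation}

Next let $\Gamma=qE_{rr}-2E_{r\tau}^2$. From $0\leq E\leq I$ we have $E_{r\tau}^2\leq eE_{rr}$ and $E_{r\tau}^2\leq q(1-E_{rr})$. Use the first bound if $E_{rr}\leq q$ and the second one otherwise. In both cases $\Gamma\geq\min(0,q^2-2qe)\geq-e^2$. The first bound also gives $\Gamma\geq E_{rr}(1-3e)\geq\frac12E_{rr}-\frac92e^2$. A convex combination of the two estimates is
$$
\Gamma\geq\tfrac1{200}E_{rr}-\tfrac{11}{10}e^2.
$$
By~\eqref{eq:L} and~\eqref{eq:far}, $q(\De L-n)-2\xi^2$ differs from $\Gamma$ by at most $C\Lambda^{-2}y\,(E_{rr}+e)$. For large $\Lambda$, inequalities~\eqref{eq:flux} and~\eqref{eq:hardy} therefore give $\int(\gamma E_{rr}+\gamma'e)\leq CD$. In particular,
\begin{equation}\label{eq:outer}
\int_{\{r\geq2R\}}(r_h/r)^{1/2}\,t\leq CD.
\end{equation}

\emph{Step 2: the core.} For a compactly supported weight $\alpha\geq0$, identity~\eqref{eq:trace} gives
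\begin{equation}\label{eq:weighted}
\int\Big[\alpha|S|^2+\tfrac12t\,\De\alpha-2A(\na\ell,\na\alpha)\Big]\leq C\int\alpha\,t\,(\eta^2+\tr Q).
\end{equation}
Take $\alpha=\exp(\Lambda'r/r_h)$ for $r\leq2R$, cut off between $2R$ and $4R$. We have $\De r\geq r(\eta^2+\tr Q)$ and $A(\na\ell,\na\ell)\leq t|\na\ell|^2$. So, for $\Lambda'\geq4$ and $r\leq2R$,
$$
\tfrac12t\,\De\alpha-2A(\na\ell,\na\alpha)\geq\tfrac12\Lambda'\alpha\,t\,(\eta^2+\tr Q).
$$
We fix $\Lambda'$ large and estimate the cutoff region by~\eqref{eq:outer}. This yields
$$
\int_{\{r\leq2R\}}\big[|S|^2+t\,(\eta^2+\tr Q)\big]\leq CD.
$$
Apply Proposition~\ref{pro:lee}(i) to $t$, cut off between $r=R$ and $r=2R$. By~\eqref{eq:ell} we get $\int_{\{r\leq R\}}t^2\leq CD$. Since $2t=t^2+t\tr Q$, and $\eta^2\geq1/2$ for $r\geq R$, the bound for $t$ follows.

For $|S|^2$ we use~\eqref{eq:weighted} with $\alpha=(r_h/r)^{1/2}$. This weight satisfies $|\na\alpha|+|\De\alpha|\leq C\alpha$, and the boundary terms vanish because $t=O(x^n)$.
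\end{proof}

A filling may extend much deeper than the black hole, on which $u$ is at least comparable to $r_h$. The deficit controls this deep part too.

\begin{lemma}\label{lem:deep}
We have $\displaystyle\int_{\{u<r_h/8\}}(1+|S|^2)\Big(\frac{r_h}u\Big)^{n-1}\leq CD$.
\end{lemma}

\begin{proof}
By~\eqref{eq:components},
$$
\De r=(n+1)r+\frac{n-1}r-2\mu r-t\,r(a-\eta^2)\geq(n+1)\Big(r-\frac{r_h}2\Big)-Cr_h\,t\,\Big(\frac{r_h}r\Big)^2.
$$
Subtract the equation of $u$ and test with $f=(r-r_h/2-u)_+$, which has compact support. We find $\int f^2\leq Cr_h^2\int t^2(r_h/r)^4\leq Cr_h^2D$. Since $f\geq r_h/4$ on $\{u<r_h/4\}$, this set has volume at most $CD$. By Proposition~\ref{pro:lee}(ii),
$$
\Vol\{u<s\}\leq CD\,(s/r_h)^n\qquad\text{for }s\leq r_h/4.
$$
A cutoff function of $u/s$ has bounded gradient and Laplacian. So~\eqref{eq:weighted} gives $\int_{\{u<s\}}|S|^2\leq C\Vol\{u<2s\}$. We conclude by summing over dyadic values of $s$.
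\end{proof}

We will often use the following consequences of $|r-u|\leq Cr_h$. We have $u\leq Cr$ everywhere, $r\leq Cu$ on $\{u\geq r_h/8\}$, and $r\leq Cr_h$ on $\{u<r_h/8\}$.

\section{Pseudo-angular map and axes}\label{sec:ang}

The projection of $\pa X$ to the sphere need not extend to $X$. We extend it as a map to $\R^n$, which is allowed to vanish. For a constant $\kappa\geq2$, to be fixed in terms of $n$, let
$$
\LL=\De+\kappa\na_{\na\ell}+\frac{n-1}{r^2}.
$$
On the model, $\LL\omega=0$ for every $\kappa$.

\begin{lemma}\label{lem:Y}
If $r_h$ is large in terms of $n$ and $\kappa$, there is $Y:X\to\R^n$ with
$$
\LL Y=0,\qquad Y=\omega+O(x^{n+1}),\qquad|Y|\leq C_\kappa,\qquad|\na Y|\leq C_\kappa/u.
$$
\end{lemma}

\begin{proof}
Let $h=(r_h/r)^{\kappa/2}u^{-1}+r^{-1}\leq C/u$. Since $\De u^{-1}\leq-u^{-1}$ and $\De\ell\geq\eta^2$,
$$
(\De+\kappa\na_{\na\ell})\,h\leq-(r_h/r)^{\kappa/2}u^{-1}-\eta^2r^{-1}\leq-c_\kappa/u.
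$$
For large $r_h$ it follows that $\LL h\leq-c_\kappa/(2u)$. The map of Proposition~\ref{pro:lee}(iii) satisfies $|\LL Y_1|\leq C_\kappa/u$. Solving on an exhaustion with the barrier $h$, we obtain $Y$ with $\LL Y=0$ and $|Y-Y_1|\leq C_\kappa/u$. Recall that $u\geq c$, so $Y$ is bounded.

The function $f=u(Y-Y_1)$ satisfies $|f|\leq C_\kappa$ and $|\De f|\leq C_\kappa(1+|\na f|)$. Its gradient is bounded, because $X$ has bounded geometry. The Ricci lower bound gives $\|\na e^{s\De}\|_{L^\infty\to L^\infty}\leq Cs^{-1/2}$ for $s\leq1$, see~\cite[Section~4.7]{BGL}. Hence
$$
\|\na f\|_\infty\leq Cs^{-1/2}\|f\|_\infty+Cs^{1/2}\|\De f\|_\infty.
$$
Taking $s$ small proves the gradient bound.

Finally, $\LL\omega=O(x^{n+3/2})$ by~\eqref{eq:asy}, and the indicial roots of $\LL$ are $0$ and $n+\kappa$. So the barrier $x^{n+1}$ applies to $Y-\omega$.
\end{proof}

We call $Y$ the \emph{pseudo-angular map}. The tensor $Z=d\Psi(\na Y)$ measures its failure to be orthogonal to $\Psi$. The drift in $\LL$ was introduced to make the equation for $Z$ coercive.

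\begin{lemma}\label{lem:Z}
For a suitable $\kappa=\kappa(n)$ we have $\int_X(|\na Z|^2+|Z|^2)\leq CD/r_h^2$.
\end{lemma}

\begin{proof}
We work with one component of $Y$ at a time. The Bochner formulas for $d\Psi$ and $dY$ give
$$
\De Z=2\dv\big(\na d\Psi(\na Y,\cdot)\big)-\na_{\na Y}(Fw)+d\Psi(\na\De Y)+K(\tr Q-Q)Z,
$$
where $\De Y=-\kappa\la w,Z\ra-(n-1)Y/r^2$. Let $\equiv$ denote equality modulo terms $\dv\mathfrak a+\mathfrak b$ with
$$
|\mathfrak a|+|\mathfrak b|\leq C|Z|+C_\kappa(|S|+t)/u,
$$
where $C$ does not depend on $\kappa$. Using $A\na Y=\na Y-d\Psi^{\mathsf T}Z$ and~\eqref{eq:ell}, we have
\begin{align*}
2\dv\big(\na d\Psi(\na Y,\cdot)\big)&\equiv2w\De Y=-2\kappa\la w,Z\ra w-2(n-1)r^{-2}Yw,\\
\na_{\na Y}(Fw)&\equiv\dv(t\,w\otimes\na Y)-t\,w\De Y\equiv0,\\
d\Psi(\na\De Y)&\equiv-\kappa\big(\na_{\na\ell}Z+aZ-\la w,Z\ra w\big)+2(n-1)r^{-2}Yw.
\end{align*}
Therefore
\begin{equation}\label{eq:Z}
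\De Z+\kappa\big(\na_{\na\ell}Z+aZ+\la w,Z\ra w\big)\equiv0.
\end{equation}

Let $W=(r/r_h)^{3/2}$ and $\mathcal R=\int W(|S|^2+t)u^{-2}$. Proposition~\ref{pro:int} and Lemma~\ref{lem:deep} give $\mathcal R\leq CD/r_h^2$. By~\eqref{eq:ell},
\begin{equation}\label{eq:divW}
\dv(W\na\ell)=W\big[2a+(n-\tfrac12)\eta^2+O(t)\big].
\end{equation}
Multiply~\eqref{eq:Z} by $-WZ$ and integrate. There are no boundary terms, as $Z=O(x^{n+1})$. The terms in $\kappa a$ cancel, and $\frac12(n-\frac12)-1\geq\frac14$. Thus
$$
\int W\big(|\na Z|^2+\kappa\eta^2|Z|^2\big)\leq C\int W|Z|^2+C_\kappa\mathcal R.
$$
On the other hand, integrating~\eqref{eq:divW} against $|Z|^2$ gives
$$
\int W|Z|^2\leq\int W\eta|Z||\na Z|+C_\kappa\mathcal R\leq\kappa^{-1/2}\int W\big(|\na Z|^2+\kappa\eta^2|Z|^2\big)+C_\kappa\mathcal R.
$$
The lemma follows for large $\kappa$.
\end{proof}

We now fix $\kappa$, and assume that $r_h$ is as large as Lemma~\ref{lem:Y} requires. Define
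$$
M_{ij}=r^2\la\na Y^i,\na Y^j\ra+Y^iY^j-\delta_{ij},\qquad\Theta=|M|^2+t^2+r^2|Z|^2.
$$
Where $Y\neq0$, let $\psi=Y/|Y|$, and let $j$ be the signed Jacobian of $(\Psi,\psi):X\to(B\times\Sp^{n-1},b+\sigma)$. We orient $X$ so that $j>0$ near infinity.

Suppose that $\Theta\leq\Theta_0$ at a point, where $\Theta_0=\Theta_0(n)$ is small. Then $V=\ker d\Psi$ has dimension $n-1$, and $r\,dY|_{V^\perp}=O(\sqrt\Theta)$. Hence
$$
(r\,dY|_V)(r\,dY|_V)^{\mathsf T}=I-Y\otimes Y+O(\sqrt\Theta).
$$
The left hand side is a singular $n\times n$ matrix, so $|Y|=1+O(\sqrt\Theta)$. It follows that the singular values $s_1,\dots,s_{n-1}$ of $r\,d\psi$ satisfy
\begin{equation}\label{eq:sing}
s_i=1+O(\sqrt\Theta),\qquad r^{n-1}|j|=s_1\cdots s_{n-1}+O(t+\Theta).
\end{equation}
In particular $|Y|\geq1/2$ and $j\neq0$ at the point. Let $\GG=\{\Theta<\Theta_0,\ j>0\}$. The function $\bar\Theta$ that equals $\Theta$ on $\GG$ and $\Theta_0$ elsewhere is then locally Lipschitz.

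\begin{lemma}\label{lem:Theta}
We have $\int_X\bar\Theta\,r^{-2}\leq CD/r_h^2$.
\end{lemma}

\begin{proof}
On $\GG$ we have $r|\na Y|\leq C$ and
$$
\na_{\na\ell}\la\na Y^i,\na Y^j\ra=\na_{\na Y^j}\la w,Z^i\ra+\na_{\na Y^i}\la w,Z^j\ra-2\na^2\ell(\na Y^i,\na Y^j).
$$
By~\eqref{eq:ell}, the leading part of the last term is $-2\eta^2\la\na Y^i,\na Y^j\ra$. In $\na_{\na\ell}M$ it cancels against the derivative of $r^2$. So, almost everywhere on $X$,
$$
|\na_{\na\ell}\bar\Theta|\leq C\,\bar\Theta^{1/2}\big(r|\na Z|+r|Z|+|S|+t\big).
$$
Moreover, $r^2\dv(r^{-2}\na\ell)=2a+(n-4)\eta^2+O(t)\geq\frac34-Ct$. Since $\bar\Theta=O(x^{2n})$, the integral of $\dv(\bar\Theta r^{-2}\na\ell)$ vanishes. Young's inequality gives
$$
\int\bar\Theta r^{-2}\leq C\int\big[|\na Z|^2+|Z|^2+(|S|^2+t)r^{-2}\big].
$$
Now apply Lemma~\ref{lem:Z} and Proposition~\ref{pro:int}.
\end{proof}

\begin{definition}
Let $p:\R^n\to\R^2$ be an orthogonal projection. An \emph{axis} for $p$ is the zero set $N$ of a smooth map $G:X\to\R^2$ that has $0$ as a regular value and satisfies $G=p(\omega)+O(x^{n+1})$. With $N_0=\{p(\omega)=0\}\subset X_0$, the \emph{excess} of $N$ is
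$$
\Ar(N)=\lim_{\delta\to0}\big[\,|N\cap X_\delta|-|N_0\cap X_{0,\delta}|\,\big].
$$
\end{definition}

The limit exists, because $N$ has dimension $n-1$ and its area element agrees with that of $N_0$ up to a factor $1+O(x^n)$.

We obtain axes from $Y$ by projecting from a random center, as in~\cite{HL}. Let $\chi=\chi(|Y|)$ be a cutoff equal to $1$ for $|Y|\leq1/4$ and to $0$ for $|Y|\geq1/2$. For $z\in\R^n$ with $|z|\leq1/8$, set $Y_z=Y-\chi z$. This map vanishes only where $Y=z$. By Sard's theorem, $N_{p,z}=\{p(Y_z)=0\}$ is an axis for almost all $(p,z)$. We write $\mathbb E$ for the mean over uniformly distributed $p$ and $z$.

\begin{proposition}\label{pro:axis}
We have $\mathbb E\,\Ar(N_{p,z})\leq CD/r_h^2$.
\end{proposition}

\begin{proof}
Let $\psi_z=Y_z/|Y_z|$. Let $J(d\psi_z)$ be the mean of the $2$-dimensional Jacobians of the projections of $d\psi_z$ to the $2$-planes tangent to $\Sp^{n-1}$ at $\psi_z$. The coarea formula gives the Crofton identities
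\begin{equation}\label{eq:crofton}
2\pi\,\mathbb E|N_{p,z}\cap X_\delta|=(n-2)\int_{X_\delta}\mathbb E\,J(d\psi_z),\qquad2\pi|N_0\cap X_{0,\delta}|=(n-2)\,I_\delta,
\end{equation}
where $I_\delta=\int_{X_{0,\delta}}r^{-2}$.

Near $(1,\dots,1)$, $J$ is a smooth symmetric function of the singular values, and it is homogeneous of degree two. Hence $J=1+\frac2{n-1}\sum(s_i-1)+O(\sum(s_i-1)^2)$. By~\eqref{eq:sing},
\begin{equation}\label{eq:J}
\mathbb E\,J(d\psi_z)\leq\frac{n-3}{n-1}\,r^{-2}+\frac2{n-1}\,r^{n-3}(1-\chi)j+C\mathcal E
\end{equation}
holds on $\GG$ with $\mathcal E=(t+\Theta)r^{-2}$. Outside $\GG$ it holds with $\mathcal E=r^{-2}(r/u)^{n-1}$. Indeed, $J(d\psi_z)\leq C|\na Y|^2|Y_z|^{-2}$, and $\mathbb E|Y_z|^{-2}\leq C$ because $n\geq3$. Also $|(1-\chi)j|\leq Cu^{1-n}$ and $r/u\geq c$. Proposition~\ref{pro:int} and Lemmas~\ref{lem:deep} and~\ref{lem:Theta} give $\int\mathcal E\leq CD/r_h^2$.

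It remains to integrate the two main terms. For the first one we use a radial vector field, as in~\cite{Bor}. Let $\rho=(r^{n-2}-r_h^{n-2})/(n-2)$, and define the smooth function $f(r)$ by $r^{n-1}Uf'=\rho$. Then $f'=O(r^{-3})$ and $f''=O(r^{-4})$. By~\eqref{eq:chain}, $\De f=r^{-2}+O(t\,r^{-2})$. By~\eqref{eq:asy}, the flux of $\na f$ through $\pa X_\delta$ is $I_\delta+o(1)$. So
$$
\int_{X_\delta}r^{-2}\leq I_\delta+CD/r_h^2+o(1).
$$
For the second term, note that $\rho\,d\tau$ is a smooth $1$-form on $B$ of norm at most $Cr^{n-3}$, and
$$
r^{n-3}(1-\chi)j\,dV=\Psi^*d(\rho\,d\tau)\wedge\Omega,\qquad\Omega=(1-\chi)\,\psi^*dV_\sigma.
$$
The form $d\Omega$ vanishes on $\GG$, and elsewhere $|d\Omega|\leq C|\na Y|^n\leq Cu^{1-n}$. Stokes' theorem gives
$$
\int_{X_\delta}r^{n-3}(1-\chi)j\leq I_\delta+C\int\mathcal E+o(1).
$$
The two coefficients in~\eqref{eq:J} add up to one. The limit defining $\Ar(N_{p,z})$ is uniform in $(p,z)$, so~\eqref{eq:crofton} concludes the proof.
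\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We still need the substitute for the Komar identity. Let $\varphi=\arg p(\omega)$ be the azimuth determined by $p$. Let $\hat e$ and $e_\varphi$ be the unit vectors along $\pa_\varphi$ for $\sigma$ and for $g$, respectively. On the model, the level sets of $\varphi$ are minimal hypersurfaces ending on the axis. On $X$ we approximate such a foliation by a steep minimal graph, in the spirit of elliptic regularization~\cite{HI}.

\begin{proposition}\label{pro:komar}
Every axis $N$ for $p$ satisfies
$$
n\,\VV(X)+2\pi\,\Ar(N)+\frac n2\int_{\pa X}(T-T_0)(\hat e,\hat e)\,\geq\,0.
$$
\end{proposition}

\begin{proof}
Cutting off $G-p(\omega)$ near infinity changes $\Ar(N)$ by an arbitrarily small amount. So we may assume that $G=p(\omega)=(\omega^1,\omega^2)$ on a small collar $\{x\leq\delta_1\}$. Let $s$ be the distance from $N$, and let $\delta\ll\delta_1$. Below, $C'$ may depend on $X$, $N$ and $\delta_1$, but not on $\delta$ or $\ep$. We always let $\ep\to0$ first.

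\emph{Step 1: a minimal graph.} For $\ep>0$, choose a smooth compact domain in $X\setminus N$ that agrees with $X_{\delta/4}$ where $s\geq\ep/2$. Modify the metric within $\{s<\ep\}$ so that the boundary has positive mean curvature. On this domain there is a circle valued function $\phi=\arg G+h$, with $h$ real valued and zero on the boundary, such that
$$
\dv\nu=0,\qquad\nu=\frac{\na\phi}{\sqrt{\ep^2+|\na\phi|^2}}.
$$
To see this, use the continuity method, multiplying the closed form $d\arg G$ by a parameter in $[0,1]$. Locally the equation is the minimal surface equation. So the usual boundary and interior gradient estimates~\cite{Spr} apply once $h$ is bounded. Testing with $(h-k)_+$ for $k\geq0$ gives
$$
\int_{\{h>k\}}|\na h|\leq(\ep+2\sup|d\arg G|)\Vol\{h>k\}.
$$
The Sobolev inequality and De Giorgi's iteration then bound $h$ from above, and $-h$ is treated in the same way.

The graph $\Sigma=\{z=\phi\}$ is minimal for the product metric $g+\ep^{-2}dz^2$, where $z\in\R/2\pi\mathbb Z$. The vertical component $v=\sqrt{1-|\nu|^2}$ of its normal is a Jacobi field. Hence $\De_\Sigma v\leq nv$ where $s>\ep$. Moreover, $v\,dA_\Sigma$ projects to $dV_g$. For every $\zeta\geq0$ on $\Sigma$ with compact support in $\{s>\ep\}$ and in the interior of $X_{\delta/4}$, we deduce
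\begin{equation}\label{eq:weak}
\int(\De_\Sigma\zeta-n\zeta)\,dV_g\leq0.
\end{equation}
If $\zeta$ is a fixed smooth function on $X\times\R/2\pi\mathbb Z$, then $\De_\Sigma\zeta=\De\zeta-\na^2\zeta(\nu,\nu)+O(\ep)$, where the derivatives are taken at fixed $z$.

\emph{Step 2: the normal near infinity.} In the collar set
$$
\varrho=(1/x-x/4)\,|p(\omega)|,\qquad f=\varrho\sin(\varphi-z).
$$
For fixed $z$, the function $f$ is smooth, and for the metric $g_H$ it satisfies $\na^2f=fg_H$ and $|\na f|^2=1+f^2$. With $n_\nu=n+1-|\nu|^2\geq n$ and $\gamma=n-\frac12$, we get
$$
(\De_\Sigma-n_\nu)f=O(x^n)(1+|f|)+O(\ep),\qquad(\De_\Sigma-n_\nu)x^\gamma\leq\big[-\tfrac12(\gamma+1)+O(x^2)\big]x^\gamma.
$$
Consider the part of $\Sigma$ over $\{\delta/4\leq x\leq\delta_1,\ s\geq\ep\}$. We have $f=0$ at $x=\delta/4$, $|f|\leq C'\ep$ at $s=\ep$, and $|f|\leq1/\delta_1$ at $x=\delta_1$. The Maximum Principle gives
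\begin{equation}\label{eq:slab}
|f|\leq C'x^{n-1/2}+O(\ep).
\end{equation}

Let $\mathcal S=\{\delta\leq x\leq2\delta\}$, a shell of volume at most $C'\delta^{-n}$. Insert $\zeta=\zeta_0^2f^2$ in~\eqref{eq:weak}. Here $\zeta_0$ is the product of a cutoff to $\{\delta/2\leq x\leq4\delta\}$ and a cutoff that vanishes for $s\leq s_1/2$ and equals one for $s\geq s_1$. Young's inequality gives
$$
\int\zeta_0^2|\na^\Sigma f|^2\,dV_g\leq C'\int\Big[f^2\big(|\na\zeta_0|^2+|\na^2\zeta_0|\big)+\zeta_0^2x^{2n}\Big]dV_g+O(\ep).
$$
Near $N$ we have $|f|\leq C's$, so the contribution of the inner cutoff tends to zero with $s_1$. By~\eqref{eq:slab}, the rest is at most $C'\delta^{n-1}+O(\ep)$.

On the left, $|\na^\Sigma f|^2=|\na f|^2-\la\nu,\na f\ra^2+O(\ep)$. Thus $\nu$ is close to the direction of $\na f$. For $g_H$ we have $\na f=\cos(\varphi-z)e_\varphi+\sin(\varphi-z)\na\varrho$ and $|\na\varrho|^2=1+\varrho^2$. So the squared sine of the angle between $\na f$ and $e_\varphi$ is at most $C'(f^2+|f|/\varrho+x^{2n})$. As $1/|p(\omega)|$ is integrable on the sphere, \eqref{eq:slab} bounds the integral of this quantity over $\mathcal S$ by $C'\delta^{1/2}+O(\ep)$. We conclude that, for every $s_1>0$,
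\begin{equation}\label{eq:tilt}
\limsup_{\ep\to0}\int_{\mathcal S\cap\{s\geq s_1\}}\big(1-\la\nu,e_\varphi\ra^2\big)\,dV_g\leq C'\delta^{1/2}.
\end{equation}

\emph{Step 3: the inequality.} Let $\zeta_1$ be a fixed nondecreasing function of $x/\delta$, equal to $0$ for $x\leq\delta$ and to $1$ on $X_{2\delta}$. Let $\zeta_2(s)$ be nondecreasing, equal to $0$ near $s=0$ and to $1$ for $s\geq s_0$, with $\int s\,(\zeta_2'')_+\,ds\leq s_0$. Such a function is obtained by smoothing $\min(s/s_0,1)$. With $\zeta=\zeta_1\zeta_2$, inequality~\eqref{eq:weak} reads $\int[n\zeta+\na^2\zeta(\nu,\nu)]\geq0$. We have
$$
\na^2\zeta(\nu,\nu)\leq\zeta_2\na^2\zeta_1(\nu,\nu)+\zeta_1\Big[(\zeta_2'')_++\frac{\zeta_2'}s\Big]+C'\zeta_2'.
$$
As $s_0\to0$, the integral of the last two terms tends to $2\pi\int_N\zeta_1$. The tensor $\na^2\zeta_1$ is bounded and supported in $\mathcal S$, and $e_\varphi$ is one of its eigenvectors up to $O(x^n)$. So~\eqref{eq:tilt} allows us to replace $\nu$ by $e_\varphi$:
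\begin{equation}\label{eq:last}
n\int_X\zeta_1+2\pi\int_N\zeta_1+\int_X\na^2\zeta_1(e_\varphi,e_\varphi)\geq-C'\delta^{1/2}.
\end{equation}

For $(X_0,N_0)$ the left hand side vanishes. Indeed, there $\na^2\zeta_1(e_\varphi,e_\varphi)=(U/r)\pa_r\zeta_1$ and $(r^{n-2}U)'=nr^{n-1}+(n-2)r^{n-3}$, so it suffices to integrate by parts and use~\eqref{eq:crofton}. For both metrics,
$$
\na^2\zeta_1(e_\varphi,e_\varphi)=(x\pa_x\zeta_1)\,\big(x\pa_x\log|\pa_\varphi|\big).
$$
By~\eqref{eq:FG}, the second factors for $g$ and $g_0$ differ by $\frac n2x^n(T-T_0)(\hat e,\hat e)+O(x^{n+1})$. The volume forms agree up to a factor $1+O(x^{n+1})$. We subtract the identity for the model from~\eqref{eq:last} and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality $\mm\leq m$ is part of Proposition~\ref{pro:map}. Apply Proposition~\ref{pro:komar} to the axes $N_{p,z}$ and take the mean. At each point of the sphere, $\hat e$ is uniformly distributed among the unit tangent vectors. Since $T-T_0$ is traceless,
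$$
\mathbb E\,(T-T_0)(\hat e,\hat e)=-\frac{(T-T_0)_{\tau\tau}}{n-1}=-\frac2n\,(m-\mm).
$$
With Proposition~\ref{pro:axis} we obtain
$$
n\,\VV(X)\geq D-2\pi\,\mathbb E\,\Ar(N_{p,z})\geq(1-C/r_h^2)\,D.
$$
Since $r_h\geq2\pi/(n\beta)$, this is~\eqref{eq:main}. All our requirements on $r_h$ depend only on $n$, and they determine $\beta_n$.

If $\VV(X)=0$, then $D=0$. If $D=0$, then $\bar\Theta\equiv0$ by Lemma~\ref{lem:Theta}. So $Q=I$, $Z=0$ and $M=0$ on the whole of $X$. This means that $|Y|=1$ and $g=\Psi^*b+r^2Y^*\sigma$. Hence $(\Psi,Y):X\to X_0$ is a local isometry. As $X$ is complete and $X_0$ is simply connected, it is an isometry.
\end{proof}

\section{Further comments}\label{sec:further}

\subsection{Sharpness}
For thermal Anti de Sitter space $X_H$ one has $\mm=0$ and
$$
n\,\VV(X_H)=\tfrac12\beta\,|\Sp^{n-1}|\,(r_h^n-r_h^{n-2})=\frac{r_h^2-1}{r_h^2+1}\int_{\pa X}(m-\mm).
$$
So neither the constant $1/n$ nor the order $\beta^2$ of the correction in~\eqref{eq:main} can be improved. For $\beta\leq\beta_n$, the least free energy among all fillings, measured from that of $X_H$, is therefore exactly the Hawking--Page value $|\Sp^{n-1}|(r_h^{n-2}-r_h^n)/16\pi G$.

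\subsection{Four dimensions}
For $n=3$, Anderson's formula~\cite{And} says that the renormalized volume equals $\frac{4\pi^2}3\chi(X)-\frac1{24}\int_X|\mathrm{Weyl}|^2$, where $\chi(X)$ is the Euler characteristic. Theorem~\ref{thm:main} then gives, for $\beta\leq\beta_3$, the sharp curvature bound
$$
\int_X|\mathrm{Weyl}|^2\leq\int_{X_0}|\mathrm{Weyl}|^2+32\pi^2\big(\chi(X)-2\big),
$$
with equality only for the large black hole.

\subsection{The remaining temperatures}
We expect the large black hole to be the unique minimizer whenever $r_h>1$, that is, for $\beta<2\pi/(n-1)$. Our proof does not give this, and we have not estimated $\beta_n$. Proposition~\ref{pro:komar} does not use the smallness of $\beta$. The missing step is the bound $2\pi\,\mathbb E\,\Ar\leq D$ in the whole range $r_h\geq1$. At $r_h=1$ that bound is an equality both on $X_0$ and on $X_H$, whereas the estimates of Sections~\ref{sec:int} and~\ref{sec:ang} are designed to be exact only on $X_0$. Theorem~\ref{thm:main} also leaves open whether there are further fillings of larger action.

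\end{document}
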